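\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\np}{\nabla_{\!\perp}}
\newcommand{\dbl}[1]{\big[\!\big[\,#1\,\big]\!\big]}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\title{An interaction Morawetz estimate and almost sure scattering\\ for the energy critical nonlinear wave equation}
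\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove almost sure scattering for the defocusing cubic wave equation on $\R^4$ with non-radial random data in $H^s\times H^{s-1}$. For the microlocal randomization, we lower Bringmann's threshold $s>\frac{11}{12}$ to $s>\frac12$. For $s>\frac7{12}$, we dispense with the randomization in physical space and treat the Wiener randomization itself.\\
The main new tool is an interaction Morawetz estimate for the wave equation, whose kernel lives on spacelike and null separated pairs of points. It also shows that every finite energy solution satisfies $\|u\|_{L^5_{t,x}}^5\lesssim E[u]^2$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns real-valued solutions of
\begin{equation}\label{eq:nlw}
\begin{cases}
-\partial_{tt}u+\Delta u=u^3,\qquad (t,x)\in\R\times\R^4,\\
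(u,\partial_tu)|_{t=0}=(u_0,u_1).
\end{cases}
\end{equation}
The equation is defocusing and energy critical: the conserved energy
\[
E[u](t)=\int_{\R^4}\tfrac12|\nabla u|^2+\tfrac12(\partial_tu)^2+\tfrac14u^4\,dx
\]
is positive and is unchanged by the symmetry $u\mapsto\lambda u(\lambda t,\lambda x)$. We denote the linear flow by $W(t)(u_0,u_1)=\cos(t|\nabla|)u_0+|\nabla|^{-1}\sin(t|\nabla|)u_1$. For data of finite energy, one has the following classical result.

\begin{thm}[Global well-posedness and scattering \cite{BG99,Nak99,SS94}]\label{thm:det}
For $(u_0,u_1)\in\dot H^1\times L^2$, there is a unique global solution of \eqref{eq:nlw} with $(u,\partial_tu)\in C_t^0(\dot H^1\times L^2)$ and $u\in L^3_{t,\mathrm{loc}}L_x^6$. It satisfies $\|u\|_{L_t^3L_x^6(\R\times\R^4)}\le C(E[u])$ and scatters in $\dot H^1\times L^2$.
\end{thm}

In $H^s\times H^{s-1}$ with $0<s<1$, the problem is supercritical and ill-posed \cite{CCT03}. One may still ask whether Theorem \ref{thm:det} survives a rough but random perturbation of the data.

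\subsection{The random data Cauchy problem}

Fix an even $\varphi\in C_c^\infty([-\frac58,\frac58]^4)$ which equals one on $[-\frac38,\frac38]^4$ and whose translates $\varphi_k=\varphi(\cdot-k)$, $k\in\Z^4$, sum to one. Let $P_k$ be the Fourier multiplier with symbol $\varphi_k$, and write $\Z^4$ as a disjoint union $I\cup\{0\}\cup(-I)$.

\begin{definition}[Unit-scale randomization]\label{def:rand}
Let $f\in H^s(\R^4)$ be real-valued, where $|s|\le1$. Suppose that $f=\sum_{k,l}f_{k,l}$, where $k\in\Z^4$, the index $l$ ranges over a countable set, and
\[
\operatorname{supp}\widehat{f_{k,l}}\subseteq k+[-\tfrac34,\tfrac34]^4,\qquad f_{-k,l}=\overline{f_{k,l}},\qquad \sum_{k,l}\langle k\rangle^{2s}\|f_{k,l}\|_{L^2}^2<\infty.
\]
Let $\{X_{k,l}\}_{k\in I\cup\{0\},\,l}$ be independent, mean zero, and uniformly sub-gaussian, with $X_{0,l}$ real, and put $X_{-k,l}=\overline{X_{k,l}}$. We call $f^\omega=\sum_{k,l}X_{k,l}f_{k,l}$ a unit-scale randomization of $f$.
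\end{definition}

The basic example is the \emph{Wiener randomization} \cite{BOP15,LM14}, in which $l$ takes a single value and $f_{k,l}=P_kf$. The \emph{microlocal randomization} of Bringmann \cite{Br21} has $l\in\Z^4$ and $f_{k,l}=P_k(\varphi_lf)$. The randomization of Spitz \cite{Spi22} further splits each $\varphi_lf$ into dyadic blocks and spherical harmonics before applying $P_k$. By orthogonality, it is also covered by Definition \ref{def:rand}.

For the Wiener randomization, Pocovnicu \cite{Poc17} obtained almost sure global existence for all $s>0$. Dodson, L\"uhrmann, and Mendelson proved almost sure scattering when the data are radial before the randomization, first for $s>\frac12$ \cite{DLM20} and then for $s>0$ \cite{DLM19}. In \cite{DLM20}, they single out the non-radial case as the final aim. To our knowledge, it has remained open for every $s<1$. The known non-radial results use more randomness: Bringmann \cite{Br21} proved scattering for the microlocal randomization when $s>\frac{11}{12}$, and Spitz \cite{Spi22} for his randomization when $s>\frac56$.

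All of these works write $u=F+v$, where $F$ is the random linear wave. Scattering follows once the energy of $v$ is bounded, and the difficult term in its increment is
\begin{equation}\label{eq:mainterm}
\iint|F|\,v^2\,|\partial_tv|\,dx\,dt.
\end{equation}

\subsection{Main result and ideas}

\begin{thm}[Almost sure scattering]\label{thm:main}
Let $(u_0,u_1)\in\dot H^1\times L^2$ and $(f_0,f_1)\in H^s\times H^{s-1}$. Assume that either
\begin{itemize}
\item[(a)] $\frac12<s<1$, and $f_0^\omega,f_1^\omega$ are the microlocal randomizations, or
\item[(b)] $\frac7{12}<s<1$, and $f_0^\omega,f_1^\omega$ are the Wiener randomizations, or any other unit-scale randomizations.
\end{itemize}
Then the following statements hold almost surely.
\begin{itemize}
\item[(i)] Equation \eqref{eq:nlw} with data $(u_0+f_0^\omega,u_1+f_1^\omega)$ has a unique global solution $u$ such that $\tilde u=u-W(t)(f_0^\omega,f_1^\omega)$ satisfies $(\tilde u,\partial_t\tilde u)\in C_t^0(\dot H^1\times L^2)$ and $\tilde u\in L^3_{t,\mathrm{loc}}L^6_x$.
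\item[(ii)] $\|u\|_{L_t^3L_x^6(\R\times\R^4)}<\infty$.
\item[(iii)] There are $(u_0^\pm,u_1^\pm)\in\dot H^1\times L^2$ such that
\[
\lim_{t\to\pm\infty}\big\|\nabla_{t,x}\big(u(t)-W(t)(u_0^\pm+f_0^\omega,u_1^\pm+f_1^\omega)\big)\big\|_{L^2}=0.
\]
\end{itemize}
\end{thm}

Part (a) improves the main theorem of \cite{Br21}. Part (b) answers the question from \cite{DLM20} for $s>\frac7{12}$, and it lowers the threshold of \cite{Spi22} from $\frac56$ to $\frac7{12}$. The proof also makes Theorem \ref{thm:det} quantitative.

\begin{thm}[Polynomial space-time bounds]\label{thm:poly}
Every solution from Theorem \ref{thm:det} satisfies
\[
\|u\|_{L^5_{t,x}(\R\times\R^4)}^5\lesssim E[u]^2\qquad\text{and}\qquad\|u\|_{L_t^3L_x^6(\R\times\R^4)}\lesssim1+E[u].
\]
\end{thm}

Polynomial bounds were known for radial solutions \cite{GSV92}. Without symmetry, the best bounds we are aware of are of exponential type \cite{Nak99,Tao06}. Tao \cite{Tao06} tentatively conjectured a polynomial bound in three dimensions. Theorem \ref{thm:poly} proves the four-dimensional analogue; we make no claim in dimension three.

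\begin{rem}
We do not know the optimal thresholds in Theorem \ref{thm:main}, but (b) cannot be extended below $s=\frac13$. Indeed, take random signs, $f_1=0$, and $f_0=\sum_{N\text{ dyadic}}N^{-s'}\cos(Nx_1)\phi(x)$, where $s<s'<\frac13$ and $\phi\ne0$ is a Schwartz function with small Fourier support. The $N$-th summand stays coherent for a time $\sim N$, so that $\|P_{Ne_1}W(t)(f_0^\omega,0)\|_{L^3_tL^6_x}\gtrsim N^{1/3-s'}$. On the other hand, (ii) and Strichartz estimates would force $W(t)(f_0^\omega,0)\in L_t^3L_x^6$.
\end{rem}

Let us describe the proof. We first bound the frequency $N$ part of $F$ pointwise by a deterministic square function $\cS_N$, up to a negligible error. For the microlocal randomization, $\cS_N^2$ is dominated by a superposition of thickened light cones. The flux of $v^4$ through each cone is controlled by the energy $\cE$ of $v$, and averaging bounds \eqref{eq:mainterm} by $N^{1/2-s}\cE$. The use of the flux in this problem is due to Bringmann \cite{Br20,Br21}, who in \cite{Br20} averaged it against the profile of a radial wave. The decay coming from randomization in physical space goes back to Murphy \cite{Mur19}. Our averaging takes the place of the bush argument and the induction on scales in \cite{Br21}.

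A Wiener randomized wave has no rate of decay, and it may refocus at arbitrarily many places. We therefore need a translation invariant bound on how often $v$ concentrates. For Schr\"odinger equations, such bounds come from interaction Morawetz estimates \cite{CGT09,CKSTT04,PV09}, which were applied to random data in \cite{SSW21}. We prove an estimate of this kind for \eqref{eq:nlw}. It pairs two energy-momentum tensors at \emph{different times}, with a kernel built from the Hessians of the convex functions $|x|$ and $\max(|t|,|x|)$. As in the div-curl lemma and in Serre's work on divergence-free tensors \cite{Ser18}, the conservation laws bound the pairing by $\cE^2$. The energy-momentum tensor is not positive semi-definite, and the main work lies in rewriting the pairing as a sum of non-negative terms.

Together with the flux and a $TT^*$ argument in the style of Tomas \cite{Tom75}, this bounds \eqref{eq:mainterm} by $N^{3/8-s}\cE^{5/4}$. The superlinear power is handled by a high-low decomposition, as in \cite{Bou98,LM14}. Moving the frequencies below $N_0$ into $v$ gives $\cE\approx N_0^{2-2s}$, and $N_0^{3/8-s}\cE^{1/4}$ is small when $s>\frac7{12}$.

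\section{Notation and preliminaries}

We write $z=(t,x)$, $\partial=(\partial_t,\nabla)$, and $\Box=\partial_t^2-\Delta$. The letter $Q$ denotes a translate of $[0,1)^5$ by an element of $\Z^5$, and $\cQ_j$ is the set of such cubes in $[j,j+1)\times\R^4$. The frequency $N\ge2^{10}$ is dyadic, and $k\sim N$ means $\|k\|_\infty\in(N/2,N]$. In estimates for the random data, implicit constants may depend on $f_0,f_1$, on the choice of randomization, and on the exponents.

\subsection{Probability theory}

We only need Khintchine's inequality, applied separately to $k\in I\cup\{0\}$ and $k\in-I$. For $2\le p<\infty$ and deterministic coefficients, it gives
\begin{equation}\label{eq:khin}
\Big\|\sum_{k,l}c_{k,l}X_{k,l}\Big\|_{L^p_\omega}\lesssim_p\Big(\sum_{k,l}|c_{k,l}|^2\Big)^{1/2}.
\end{equation}

\subsection{Harmonic analysis}

The next lemma is a version of the $\ell^2_{k,l}$-estimate in \cite{Br21}. By Bernstein's inequality, it also holds with $L^2$ in place of $L^1$.

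\begin{lem}[$\ell^2L^1$-estimate]\label{lem:l2l1}
For $|s|\le1$, we have $\sum_{k,l\in\Z^4}\langle k\rangle^{2s}\|P_k(\varphi_lf)\|_{L^1}^2\lesssim\|f\|_{H^s}^2$.
\end{lem}

\begin{proof}
Since $\|g\|_{L^1}\lesssim\sum_{|\alpha|\le3}\|(x-l)^\alpha g\|_{L^2}$, Plancherel's theorem and the product rule bound the sum over $k$ by $\sum_{|\alpha|\le3}\|(x-l)^\alpha\varphi_lf\|_{H^s}^2$. It remains to see that $f\mapsto(\phi(\cdot-l)f)_l$ maps $H^s$ to $\ell^2H^s$ for each $\phi\in C_c^\infty$. For $s=1$, this is the product rule. For $s=-1$, it is the product rule for the adjoint. The other cases follow by interpolation.
\end{proof}

\subsection{Strichartz estimates}

Fix a real $\psi\in C_c^\infty([-1,1]^4)$ which equals one on $[-\frac34,\frac34]^4$, and let $\widetilde P_k$ have symbol $\psi(\cdot-k)$. We use the dispersive estimate of Klainerman and Tataru \cite{KT99} in a form that records the distance to the light cone.

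\begin{lem}[Kernel estimate]\label{lem:kernel}
For $k\sim N$, the convolution kernel of $e^{\pm it|\nabla|}\widetilde P_k^2$ is bounded by a constant multiple of
\[
K_N(t,x):=\langle t/N\rangle^{-3/2}\langle|t|-|x|\rangle^{-5}.
\]
\end{lem}

\begin{proof}
If $|t|\le N$, all derivatives of $t(|\xi|-\xi\cdot k/|k|)$ are bounded on the support of $\psi(\cdot-k)$. Hence the kernel is $O(\langle x\pm tk/|k|\rangle^{-5})$, which suffices.

Let $|t|\ge N$, and let $a\in C_c^\infty((-3,3))$ equal one on $[-2,2]$. The Fourier transform of the surface measure on $S^3$ has the form $e^{i|y|}b_+(|y|)+e^{-i|y|}b_-(|y|)$, with $|b_\pm^{(j)}(\rho)|\lesssim_j\langle\rho\rangle^{-3/2-j}$. Integrating by parts in $|\xi|$, we see that the kernel of $e^{\pm it|\nabla|}a(|\nabla|-|k|)$ is
\[
O\big(N^3\langle N|x|\rangle^{-3/2}\langle|t|-|x|\rangle^{-10}\big).
\]
This is $O(K_N)$, both for $|x|\ge|t|/2$ and for $|x|\le|t|/2$. Applying $\widetilde P_k^2$ preserves the bound, since the modulus of its kernel is a fixed rapidly decaying function.
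\end{proof}

The theorem of Keel and Tao \cite{KT98}, applied to $e^{\pm iNt|\nabla|}\widetilde P_k$, and Bernstein's inequality now give the refined Strichartz estimate of \cite{KT99}:
\begin{equation}\label{eq:strich}
\|e^{\pm it|\nabla|}\widetilde P_kg\|_{L_t^qL_x^p}\lesssim N^{1/q}\|g\|_{L^2}\qquad\text{if }k\sim N,\quad q,p\ge2,\quad\tfrac1q+\tfrac3{2p}\le\tfrac34.
\end{equation}

\section{Probabilistic Strichartz estimates}

Let $\frac12<s<1$ and $\varepsilon>0$. We define
\[
f_{i,N}^\omega=\sum_{k\sim N}\sum_lX_{k,l}(f_i)_{k,l},\qquad F_N=W(t)(f_{0,N}^\omega,f_{1,N}^\omega),\qquad g^i_{k,l}=|\nabla|^{-i}(f_i)_{k,l},\qquad i=0,1.
\]
By Definition \ref{def:rand},
\begin{equation}\label{eq:gsum}
\sum_{k\sim N}\sum_l\|g^i_{k,l}\|_{L^2}^2\lesssim N^{-2s}.
\end{equation}
For the microlocal randomization, \eqref{eq:gsum} also holds with $L^1$ in place of $L^2$. This follows from Lemma \ref{lem:l2l1}, since $|\nabla|^{-1}\widetilde P_k$ has norm $O(N^{-1})$ on $L^1$. We introduce the deterministic functions
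\[
\cS_N=\Big(\sum_{i,\pm}\sum_{k\sim N}\sum_l|e^{\pm it|\nabla|}g^i_{k,l}|^2\Big)^{1/2}\qquad\text{and}\qquad\cS_N^*=\langle z\rangle^{-10}*\cS_N,
\]
where the convolution is in space-time. By Minkowski's inequality, for $(q,p)$ as in \eqref{eq:strich},
\begin{equation}\label{eq:Sstrich}
\|\cS_N^*\|_{L_t^qL_x^p}\lesssim\|\cS_N\|_{L_t^qL_x^p}\lesssim N^{1/q-s}.
\end{equation}
The space-time Fourier transform of $G=e^{\pm it|\nabla|}g^i_{k,l}$ is supported in a ball of radius $3$ around $(\pm|k|,k)$. Thus $|G|+N^{-1}|\partial G|\lesssim\langle z\rangle^{-10}*|G|$. Together with \eqref{eq:khin}, this yields
\begin{equation}\label{eq:loccon}
\cS_N(z)+\|F_N(z)\|_{L^p_\omega}+N^{-1}\|\partial F_N(z)\|_{L_\omega^p}\lesssim_p\inf_Q\cS_N^*\qquad\text{for }z\in Q.
\end{equation}

\begin{lem}[Probabilistic Strichartz estimate, cf.\ \cite{Br21,DLM20}]\label{lem:prob}
Almost surely, for all large $N$ and $(q,p)\in\{(3,6),(4,4),(4,6)\}$,
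\[
\|F_N\|_{L_t^qL_x^p}\le N^{1/q-s+\varepsilon}\qquad\text{and}\qquad\|F_N(0)\|_{L^4}+N^{-1}\|\partial F_N(0)\|_{L^2}\le N^{-s+\varepsilon}.
\]
\end{lem}

\begin{proof}
By Minkowski's inequality, \eqref{eq:khin}, \eqref{eq:gsum}, and \eqref{eq:Sstrich}, the $L^6_\omega$-norms of the left-hand sides are $O(N^{1/q-s})$ and $O(N^{-s})$. Now use Markov's inequality and the Borel--Cantelli lemma.
\end{proof}

\begin{lem}[Domination by the square function]\label{lem:dom}
Almost surely, for all large $N$, there are numbers $a_Q\ge0$ such that
\[
|F_N|\le N^\varepsilon\cS_N^*+\sum_Qa_Q1_Q\qquad\text{and}\qquad\|a_Q\|_{\ell^4}\le N^{-2}.
\]
\end{lem}

\begin{proof}
Put $A_Q=\sup_Q|F_N|$ and $s_Q=\inf_Q\cS_N^*$, and let $p>5$. Sobolev embedding on subcubes of side $N^{-1}$ gives $A_Q^p\lesssim N^5\int_Q(|F_N|^p+|N^{-1}\partial F_N|^p)$. Hence $\mathbb EA_Q^p\lesssim N^5s_Q^p$ by \eqref{eq:loccon}. Let $a_Q=A_Q$ if $A_Q>N^\varepsilon s_Q$, and $a_Q=0$ otherwise. Then
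\[
\mathbb E\sum_Qa_Q^4\lesssim N^{5-\varepsilon(p-4)}\sum_Qs_Q^4\le N^{5-\varepsilon(p-4)}\|\cS_N^*\|_{L^4_{t,x}}^4\lesssim N^{-10}
\]
for large $p$. We conclude as in Lemma \ref{lem:prob}.
\end{proof}

\section{The interaction Morawetz estimate}

This section is deterministic. We work with test functions on space-time, so that no boundary terms occur, and pass to actual solutions in Section \ref{sec:nonlinear}. For functions on $\R^4$, let
\[
\|B\|_*=\|B\|_{L^{4/3}}+\sup_{y\in\R^4}\int\frac{|B(x)|}{|x-y|}\,dx.
\]

\begin{definition}[Approximate solution]
For a real $w\in C_c^\infty(\R^{1+4})$, set $\cN=-\Box w-w^3$ and $B=(|w\cN|-\frac14w^4)_+$. We call $w$ an approximate solution of size $M$ if
\[
\int|\cN||\partial w|\,dz+\int\|B(t)\|_*\,dt\le M.
\]
\end{definition}

\begin{prop}[Interaction Morawetz estimate]\label{prop:IM}
If $w_1,w_2$ are approximate solutions of size $M$, then
\[
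\int_{\R^{1+4}}\int_{S^3}\int_\R\Big(w_1^2\big((Lw_2)^2+w_2^4\big)+\lambda^2w_1^4(Lw_2)^2\Big)\,d\lambda\,d\theta\,dz'\lesssim M^2.
\]
Here $L=\partial_t+\theta\cdot\nabla$, the function $w_1$ is evaluated at $z'+\lambda(1,\theta)$, and $w_2$ is evaluated at $z'$.
\end{prop}

\subsection{The kernels}

Indices are raised, and traces are taken, with the metric $m=\operatorname{diag}(-1,1,1,1,1)$. Products of covectors are symmetrized tensor products. We set
\[
r=|x|,\quad\mu=\max(|t|,r),\quad H=1_{\{|t|<r\}},\quad n=\partial r,\quad\ell=\partial(|t|-r),\quad\Pi=r\,\partial^2r,
\]
where $\partial^2$ is the Hessian. Greek subscripts on $r$ and $\mu$ denote derivatives. The tensor $\Pi$ is the projection onto the spatial directions orthogonal to $x$, and we write $\np w=\Pi\nabla w$. One has
\begin{equation}\label{eq:frame}
m=\Pi-\ell\ell-2\ell n,\qquad\tr\Pi=3,\qquad\tr(\ell\ell)=0,\qquad\tr(\ell n)=-1.
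\end{equation}
Let $\sigma=r^{-3}\delta(|t|-r)$. In other words, $\int\phi\,\sigma=\int_{S^3}\int_\R\phi(\lambda,\lambda\theta)\,d\lambda\,d\theta$. At the point $\lambda(1,\theta)$, we have $r=|\lambda|$ and $\ell^\alpha\partial_\alpha=-\operatorname{sgn}(\lambda)L$. Finally, let
\[
\Gamma=4Hr^{-2}\Pi+3r^2\sigma\,\ell\ell\qquad\text{and}\qquad Y=8Hr^{-3}n+3r\sigma\,\ell,
\]
and let $\partial Y$ be the symmetrized derivative of $Y$.

\begin{lem}[Kernel identities]\label{lem:ids}
In the sense of distributions on $\R^{1+4}$,
\begin{gather}
\partial^2\mu=Hr^{-1}\Pi+r^3\sigma\,\ell\ell,\label{eq:K0}\\
\mu_{\alpha\beta}r_{\gamma\kappa}-\mu_{\beta\gamma}r_{\alpha\kappa}=\partial_\alpha(\mu_\beta r_{\gamma\kappa})+\partial_\gamma(\mu_{\alpha\beta}r_\kappa)-\partial_\alpha\partial_\gamma(\mu_\beta r_\kappa),\label{eq:Kdiv}\\
\Box r^{-1}=r^{-3},\qquad|\Box(r^{-1}\mu_\beta)|\lesssim r^{-3}+r\sigma,\qquad\Box(Hr^{-2})=\sigma,\label{eq:K1}\\
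\Box\Gamma=\partial Y+\sigma(2m+5\ell\ell-\Pi),\qquad\tr\partial Y=5\sigma.\label{eq:K2}
\end{gather}
\end{lem}

\begin{proof}
Each kernel that is differentiated $j\in\{0,1,2\}$ times in these formulas is a measure which locally gives mass $O(\epsilon^{j+1})$ to $\{r\le\epsilon\}$. By a cutoff argument, it therefore suffices to work in $\{r>0\}$. There $r$ is smooth, and \eqref{eq:Kdiv} is the product rule. By reflection, we may take $t>0$ in the remaining identities. Then $\mu=r+(t-r)_+$ and $\partial\ell=-\Pi/r$, which gives \eqref{eq:K0}.

For $f=f(x)$ and $g=g(t-r)$, we have
\begin{equation}\label{eq:boxprod}
\Box(fg)=-g\,\Delta f+g'\,\big(2\partial_r+\tfrac3r\big)f.
\end{equation}
Since $\Delta r^{-1}=-r^{-3}$, $\Delta r^{-2}=0$, and $\partial\mu=(1-H,Hx/r)$, this proves \eqref{eq:K1}.

Acting on Cartesian components, $\Delta_{S^3}n=-3n$. Consequently, $\Delta_{S^3}\Pi=6nn-2\Pi$ and $\Delta_{S^3}(\ell\ell)=6\ell n+2\Pi$. Note also that $\partial^2r^{-2}=r^{-4}(6nn-2\Pi)$. With $\delta'=\delta'(t-r)$, formula \eqref{eq:boxprod} and the product rule give
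\begin{align*}
\Box(Hr^{-2}\Pi)&=-H\partial^2r^{-2}+\sigma\Pi,\\
\Box(r^2\sigma\,\ell\ell)&=r^{-2}\delta'\ell\ell+\sigma(\ell\ell-6\ell n-2\Pi),\\
\partial Y&=-4H\partial^2r^{-2}+3r^{-2}\delta'\ell\ell-\sigma(14\ell n+3\Pi).
\end{align*}
Thus $\Box\Gamma-\partial Y=\sigma(3\ell\ell-4\ell n+\Pi)$, and \eqref{eq:K2} follows from \eqref{eq:frame}.
\end{proof}

\subsection{Flux and Morawetz estimates}

For an approximate solution $w$, we define
\[
D^{\alpha\beta}=\partial^\alpha w\,\partial^\beta w,\qquad\cL=-\tfrac12\tr D-\tfrac14w^4,\qquad\bT=D+m\cL,\qquad V=\tfrac14w^4+\tfrac12w\cN.
\]
Here $\bT$ is the energy-momentum tensor and $\bT^{00}$ is the energy density. Direct computation gives
\begin{equation}\label{eq:laws}
\partial_\alpha\bT^{\alpha\beta}=\cN\partial^\beta w,\qquad\cL=V+\tfrac14\Box(w^2),\qquad|V-\tfrac14w^4|\le\tfrac18w^4+\tfrac12B.
\end{equation}
In particular, the divergence of $\bT$ has $L^1$-norm at most $M$.

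\begin{lem}[One-point estimates]\label{lem:one}
Let $w$ be an approximate solution of size $M$, and center all kernels at an arbitrary point $z_0=(t_0,x_0)$. Then
\begin{equation}\label{eq:one}
\int r^3\sigma\big((Lw)^2+w^4\big)+r\sigma w^2+r^{-1}\big(|\np w|^2+|V|\big)+r^{-3}w^2\lesssim M.
\end{equation}
Moreover, the function
\[
q(z_0)=\int Hr^{-2}\big(|\nabla w|^2+w^4\big)+r^2\sigma(Lw)^2+\sigma w^2
\]
satisfies $\int q(t_0,x)|b(x)|\,dx\lesssim M\|b\|_*$ for all $t_0$ and all functions $b$.
\end{lem}

\begin{proof}
Let $\rho(x)=\bT^{00}(t_0,x)+\int|\cN||\partial w|(t,x)\,dt$. Since $w$ vanishes for large $|t|$, the energy identity gives $\|\rho\|_{L^1}\le2M$. We integrate the energy identity first over $\{r\le2R-|t-t_0|\}$ between two times, and then over the solid cones $\{r\le|t-t_0|\le R\}$. This yields, for every $R>0$,
\begin{equation}\label{eq:local}
\sup_{|t-t_0|\le R}\int_{r\le R}\bT^{00}\,dx+\int_{r\le R}r^3\sigma\big((Lw)^2+w^4\big)\lesssim\int_{r\le2R}\rho\,dx.
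\end{equation}
Hardy's inequality on each line $\lambda\mapsto z_0+\lambda(1,\theta)$ gives
\[
\int r\sigma w^2\lesssim\int r^3\sigma(Lw)^2\qquad\text{and}\qquad\int\sigma w^2\lesssim\int r^2\sigma(Lw)^2.
\]
Letting $R\to\infty$ in \eqref{eq:local}, we control the terms in \eqref{eq:one} that contain $\sigma$. The others are controlled by the last inequality in \eqref{eq:laws} and the classical Morawetz identity
\[
\int r^{-1}\big(|\np w|^2+3V\big)+\tfrac34r^{-3}w^2=\int r_{\alpha\beta}\bT^{\alpha\beta}=-\int\cN r_\beta\partial^\beta w.
\]
Finally, we apply \eqref{eq:local} on dyadic shells and obtain
\[
q(z_0)\lesssim\sum_{R\in2^\Z}R^{-1}\int_{r\le2R}\rho\,dx\lesssim\int\frac{\rho(x)}{|x-x_0|}\,dx.
\]
Since $\rho$ does not depend on $x_0$, the last claim follows from Fubini's theorem.
\end{proof}

\subsection{The two-point identity}

\begin{proof}[Proof of Proposition \ref{prop:IM}]
We write $\dbl{\cdots}$ for the integral over $(z,z')$ in which quantities built from $w_1$ are evaluated at $z$, quantities built from $w_2$ at $z'$, and all kernels at $z-z'$. This includes the directions that define $L$ and $\np$. Sums $\sum_{i,j}$ run over $(i,j)=(1,2),(2,1)$. For symmetric tensors $A,A'$, let $\Gamma(A)=\Gamma_{\alpha\beta}A^{\alpha\beta}$ and
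\[
\cR(A,A')=(\mu_{\alpha\beta}r_{\gamma\kappa}-\mu_{\beta\gamma}r_{\alpha\kappa})\big(A^{\alpha\beta}A'^{\gamma\kappa}+A'^{\alpha\beta}A^{\gamma\kappa}\big).
\]
We estimate $\mathcal I=\dbl{\cR(\bT_1,\bT_2)}$ from above and from below.

\emph{Step 1: The upper bound.} Insert \eqref{eq:Kdiv} and integrate by parts, so that every derivative produces a divergence of $\bT_1$ or $\bT_2$. The last term of \eqref{eq:Kdiv} contributes $O(M^2)$. The other two contribute $O(M)$ times the supremum, over all centers and both solutions, of the absolute values of
\begin{align*}
\int\mu_\beta r_{\gamma\kappa}\bT^{\gamma\kappa}&=\int r^{-1}\mu_\beta\big(|\np w|^2+3\cL\big),\\
\int r_\kappa\mu_{\alpha\beta}\bT^{\alpha\beta}&=\int r^{-1}Hr_\kappa\big(|\np w|^2+3\cL\big)+r_\kappa r^3\sigma(Lw)^2.
\end{align*}
Note that $Hr_\kappa$ is either $\mu_\kappa$ or zero. We substitute $\cL=V+\frac14\Box(w^2)$ and move $\Box$ onto the kernel. By \eqref{eq:K1} and \eqref{eq:one}, both integrals are $O(M)$. Hence $|\mathcal I|\lesssim M^2$.

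\emph{Step 2: Expansion.} On the cone $z-z'=\lambda(1,\theta)$, define
\[
U=\lambda\big(Lw_1\,\np w_2-Lw_2\,\np w_1\big)\qquad\text{and}\qquad Z_\pm=w_1\np w_2\pm w_2\np w_1.
\]
From \eqref{eq:K0} and $\partial^2r=\Pi/r$, we get $\cR(m,A)=\Gamma(A)$, $\cR(m,m)=12Hr^{-2}$, and
\[
\cR(D_1,D_2)=2Hr^{-2}\big(|\np w_1|^2|\np w_2|^2-(\np w_1\cdot\np w_2)^2\big)+\sigma|U|^2\ge\sigma|U|^2.
\]
Therefore
\begin{equation}\label{eq:expand}
\mathcal I\ge\dbl{\sigma|U|^2}+\sum_{i,j}\dbl{\cL_i\Gamma(D_j)}+12\dbl{Hr^{-2}\cL_1\cL_2}.
\end{equation}

\emph{Step 3: The Lagrangian terms.} We have $\cL_1\cL_2=V_1V_2+\frac18\sum_{i,j}\Box(w_i^2)(V_j+\cL_j)$. By \eqref{eq:K1},
\begin{equation}\label{eq:LL}
12\dbl{Hr^{-2}\cL_1\cL_2}=12\dbl{Hr^{-2}V_1V_2}+\sum_{i,j}\dbl{\sigma w_i^2\big(\tfrac32V_j+\tfrac32\cL_j\big)}.
\end{equation}
Next, $\dbl{\cL_i\Gamma(D_j)}=\dbl{V_i\Gamma(D_j)}+\frac14\dbl{w_i^2(\Box\Gamma)(D_j)}$. We insert \eqref{eq:K2} and write
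\[
(\partial Y)(D_j)=(\partial Y)(\bT_j)-5\sigma\cL_j.
\]
Since $|Y|\lesssim r^{-3}+r\sigma$, integration by parts and \eqref{eq:one} give $\dbl{w_i^2(\partial Y)(\bT_j)}=O(M^2)$. Thus
\begin{equation}\label{eq:LG}
\begin{aligned}
\dbl{\cL_i\Gamma(D_j)}&=\dbl{V_i\Gamma(D_j)}+O(M^2)\\
&\quad+\dbl{\sigma w_i^2\big(-\tfrac54\cL_j+\tfrac12\tr D_j+\tfrac54(Lw_j)^2-\tfrac14|\np w_j|^2\big)}.
\end{aligned}
\end{equation}

\emph{Step 4: Completing the square on the cone.} The product $U\cdot Z_+$ is the sum of
\begin{equation}\label{eq:half}
\tfrac\lambda2\big(L(w_1^2)\,|\np w_2|^2-Lw_2\,\np w_2\cdot\np(w_1^2)\big)
\end{equation}
and its image under the exchange $w_1\leftrightarrow w_2$, $\lambda\to-\lambda$. Fix $z'$, and write $(\tau,\xi)=\partial w_2(z')$, $\xi_\perp=\xi-(\theta\cdot\xi)\theta$, and $\phi(\lambda,\theta)=w_1^2(z'+\lambda(1,\theta))$. Then \eqref{eq:half} equals
\[
\tfrac12\big(|\xi_\perp|^2\lambda\partial_\lambda\phi-(\tau+\theta\cdot\xi)\,\xi_\perp\cdot\nabla_{S^3}\phi\big).
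\]
We integrate by parts in $\lambda$ and $\theta$, using
\[
\operatorname{div}_{S^3}\big((\tau+\theta\cdot\xi)\xi_\perp\big)=|\xi_\perp|^2-3(\theta\cdot\xi)(\tau+\theta\cdot\xi).
\]
This shows that \eqref{eq:half} has the same integral over $\R\times S^3$ as
\[
-\tfrac32\phi\,(\theta\cdot\xi)(\tau+\theta\cdot\xi)=\tfrac34w_1^2\big(|\np w_2|^2-(Lw_2)^2-\tr D_2\big).
\]
We also have the algebraic identity
\[
|U|^2=|U-\tfrac14Z_+|^2+\tfrac1{16}|Z_-|^2+\tfrac12U\cdot Z_+-\tfrac18\sum_{i,j}w_i^2|\np w_j|^2.
\]
Dropping the two squares, we obtain
\begin{equation}\label{eq:UU}
\dbl{\sigma|U|^2}\ge\sum_{i,j}\dbl{\sigma w_i^2\big(\tfrac14|\np w_j|^2-\tfrac38(Lw_j)^2-\tfrac38\tr D_j\big)}.
\end{equation}

\emph{Step 5: Conclusion.} Insert \eqref{eq:LL}, \eqref{eq:LG}, and \eqref{eq:UU} into \eqref{eq:expand}. The terms $\sigma w_i^2|\np w_j|^2$ cancel. The terms involving $\cL_j$ and $\tr D_j$ combine to $\frac14\cL_j+\frac18\tr D_j=-\frac1{16}w_j^4$. By Step 1,
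\begin{equation}\label{eq:final}
12\dbl{Hr^{-2}V_1V_2}+\sum_{i,j}\dbl{V_i\Gamma(D_j)+\sigma w_i^2\big(\tfrac78(Lw_j)^2+\tfrac32V_j-\tfrac1{16}w_j^4\big)}\le CM^2.
\end{equation}
By \eqref{eq:laws}, we can write $V_i=V_i^\circ+O(B_i)$ with $\frac18w_i^4\le V_i^\circ\le\frac38w_i^4$. Replacing $V_i$ by $V_i^\circ$ changes the left-hand side of \eqref{eq:final} by at most a multiple of
\[
\sum_{i,j}\int B_iq_j\,dz+\dbl{r^{-2}B_1B_2}\lesssim M^2.
\]
Here we used Lemma \ref{lem:one} and the Hardy--Littlewood--Sobolev inequality in space. After the replacement, all terms are non-negative, because
\[
\Gamma(D_j)\ge3r^2\sigma(Lw_j)^2\qquad\text{and}\qquad\tfrac32V_j^\circ-\tfrac1{16}w_j^4\ge\tfrac18w_j^4.
\]
The terms with $(i,j)=(1,2)$ give the proposition.
\end{proof}

\begin{cor}[Space-time bounds]\label{cor:IM}
Let $w$ be an approximate solution of size $M$, and let $h_Q=\int_Qw^2|\partial w|\,dz$. Then
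\[
\int|w|^5\,dz+\sum_Q\big(h_Q^{4/3}+h_Q^2\big)\lesssim M^2\qquad\text{and}\qquad\sup_{z'}\int\frac{w^4(z)\,dz}{\langle|t-t'|-|x-x'|\rangle^2}\lesssim M.
\]
\end{cor}

\begin{proof}
For $(y,\theta)\in\R^4\times S^3$, let $\phi(t)=w(t,y+t\theta)$, so that $\phi'=Lw$. Proposition \ref{prop:IM} with $w_1=w_2=w$ gives
\begin{equation}\label{eq:xray}
\iint\|\phi\|_{L^2}^2\big(\|\phi'\|_{L^2}^2+\|\phi\|_{L^4}^4\big)\,dy\,d\theta\lesssim M^2.
\end{equation}
The $L^5$-bound follows, since $\|\phi\|_{L^\infty}^3\le3\int\phi^2|\phi'|\lesssim\|\phi'\|_{L^2}^2+\|\phi\|_{L^4}^4$.

We have $|\partial w|\lesssim\int_{S^3}|Lw|\,d\theta$, and the lines meeting a given cube $Q$ correspond to a set of $(y,\theta)$ of measure $O(1)$. By H\"older's inequality,
\[
\sum_Qh_Q^{4/3}\lesssim\iint\sum_Q\Big(\int1_Q(t,y+t\theta)\,\phi^2|\phi'|\,dt\Big)^{4/3}dy\,d\theta\le\iint\Big(\int\phi^2|\phi'|\,dt\Big)^{4/3}dy\,d\theta.
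\]
Since $\int\phi^2|\phi'|\le\|\phi\|_{L^\infty}\|\phi\|_{L^2}\|\phi'\|_{L^2}\lesssim(\|\phi\|_{L^2}\|\phi'\|_{L^2})^{3/2}$, this is $O(M^2)$ by \eqref{eq:xray}.

Next, apply Proposition \ref{prop:IM} to $w_1=w(\cdot+a)$ and $w_2=w$. Keep only the last term, restrict to $1\le\lambda\le2$, and integrate over $a\in\R^{1+4}$ with $|a|\le10$. The result is
\[
\sum_Qh_Q^2\le\sum_Q\int_Qw^4\int_Q|\partial w|^2\lesssim M^2.
\]
For the last claim, integrate the bound on $\int r^3\sigma w^4$ in \eqref{eq:one}, centered at $(t'+c,x')$, against $\langle c\rangle^{-2}dc$.
\end{proof}

\section{Nonlinear evolution: Stability theory and space-time estimates}\label{sec:nonlinear}

For a real-valued forcing term $F$, we consider
\begin{equation}\label{eq:forced}
\Box v+(v+F)^3=0,\qquad(v,\partial_tv)|_{t=0}=(v_0,v_1)\in\dot H^1\times L^2.
\end{equation}

\begin{prop}[{Conditional scattering \cite[Lemma 3.1 and Theorem 1.3]{DLM20}}]\label{prop:reduction}
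Let $F\in L_t^3L_x^6(\R\times\R^4)$. Then \eqref{eq:forced} has a unique maximal solution with $(v,\partial_tv)\in C_t^0(\dot H^1\times L^2)$ and $v\in L^3_{t,\mathrm{loc}}L^6_x$. If $E[v]$ is bounded on the maximal interval, then $v$ is global, lies in $L_t^3L_x^6(\R\times\R^4)$, and scatters in $\dot H^1\times L^2$ in both time directions.
\end{prop}

Assume from now on that $F\in L_t^3L_x^6\cap L_t^4L_x^4\cap L_t^4L_x^6$. For $T\ge0$ in the maximal interval, set
\[
\cE(T)=E[v](0)+\|F\|_{L^4_tL^4_x}^4+\|F\|_{L_t^4L_x^6}^4+\int_0^T\!\!\int|(v+F)^3-v^3|\,|\partial v|\,dx\,dt.
\]
This function is finite and continuous. By the energy identity, $E[v](t)\le\cE(T)$ on $[0,T]$.

\begin{prop}[Interaction and flux estimates]\label{prop:v}
Write $\cE=\cE(T)$, replace $v$ and $\partial v$ by zero outside $[0,T]$, and let $h_Q=\int_Qv^2|\partial v|\,dz$. Then
\begin{gather}
\sup_t\int\big(|\partial v|^2+v^4\big)\,dx\le4\cE,\label{eq:ven}\\
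\sup_{z'}\int\langle|t-t'|-|x-x'|\rangle^{-2}v^4(z)\,dz\lesssim\cE,\label{eq:vflux}\\
\int|v|^5\,dz+\sum_Q\big(h_Q^{4/3}+h_Q^2\big)\lesssim\cE^2.\label{eq:vint}
\end{gather}
The implicit constants are absolute.
\end{prop}

\begin{proof}
The first bound is immediate. Within this proof, we replace $F$ by $1_{[0,T]}F$ and continue $v$ outside $[0,T]$ by solutions of \eqref{eq:nlw}. By Theorem \ref{thm:det}, we then have $v\in L_t^3L_x^6$, $\Box v\in L_t^1L_x^2$, and $E[v]\le\cE$ on all of $\R$.

Approximate $(v_0,v_1)$ in $\dot H^1\times L^2$ and $\Box v$ in $L_t^1L_x^2$ by test functions, and let $v^{(j)}$ solve the corresponding linear problems. These functions are smooth and supported in $\{|x|\le|t|+R_j\}$ for some $R_j\ge j$. By Strichartz estimates, $v^{(j)}\to v$ in $L_t^3L_x^6$ and $\partial v^{(j)}\to\partial v$ in $L_t^\infty L_x^2$. Let $\chi\in C_c^\infty(\R)$ equal one on $[-1,1]$, and set $\chi_j=\chi(t/R_j)$ and $w_j=\chi_jv^{(j)}$. Then
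\[
g_j:=\Box w_j+(w_j+F)^3=\big(\chi_j\Box v^{(j)}+(w_j+F)^3\big)+2\chi_j'\partial_tv^{(j)}+\chi_j''v^{(j)}.
\]
The first summand tends to zero in $L_t^1L_x^2$. On the support of $\chi_j$, Hardy's inequality gives $\|v^{(j)}(t)\|_{L^2}\lesssim R_j\|\nabla v^{(j)}(t)\|_{L^2}$. Hence
\[
\|g_j\|_{L_t^1L_x^2}+\|\partial w_j\|_{L_t^\infty L_x^2}\lesssim\cE^{1/2}+o(1).
\]
The error of $w_j$ is $\cN_j=(w_j+F)^3-w_j^3-g_j$. Since $F$ is supported in $[0,T]$, where $w_j=v^{(j)}$ for large $j$, we get $\int|\cN_j||\partial w_j|\lesssim\cE+o(1)$. By Young's inequality, $B_j\lesssim F^4+|g_jw_j|$. The inequalities of H\"older, Sobolev, and Hardy give
\[
\|F^4\|_*\lesssim\|F\|_{L^4}^4+\|F\|_{L^6}^4\qquad\text{and}\qquad\|g_jw_j\|_*\lesssim\|g_j\|_{L^2}\|\nabla w_j\|_{L^2}.
\]
Thus $w_j$ is an approximate solution of size $O(\cE)+o(1)$. Along a subsequence, $(w_j,\partial w_j)\to(v,\partial v)$ almost everywhere in $[0,T]\times\R^4$. Corollary \ref{cor:IM} and Fatou's lemma finish the proof.
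\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
The first bound is \eqref{eq:vint} with $F=0$ and $T\to\infty$, together with time reflection. Let $E=E[u]>0$, and let $J$ be an interval with $\|u\|_{L^3_tL^6_x(J)}^3=E^{1/2}$. Strichartz estimates give $\|u\|_{L_t^2L_x^8(J)}\lesssim E^{1/2}$, and therefore
\[
E^{1/2}\le\|u\|_{L^5_{t,x}(J)}^{5/3}\|u\|_{L_t^2L_x^8(J)}^{4/3}\lesssim E^{2/3}\|u\|_{L^5_{t,x}(J)}^{5/3}.
\]
Hence $\|u\|_{L^5_{t,x}(J)}^5\gtrsim E^{-1/2}$, and there are $O(E^{5/2})$ disjoint intervals of this kind. It follows that $\|u\|_{L_t^3L_x^6}^3\lesssim E^{1/2}+E^3$.
\end{proof}

\section{The energy increment and the bootstrap argument}

We keep the notation of Proposition \ref{prop:v} and write $h=v^2|\partial v|$. The next two proofs use only \eqref{eq:ven}--\eqref{eq:vint}. These bounds persist under space-time translations of $v$, at the cost of an absolute factor in \eqref{eq:vint}. Since $\cS_N^*$ is an integrable superposition of translates of $\cS_N$, it suffices in both cases to estimate $\int\cS_Nh\,dz$.

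\begin{prop}[Energy increment for the microlocal randomization]\label{prop:micro}
For the microlocal randomization, $\int\cS_N^*h\,dz\lesssim N^{\frac12-s}\cE$.
\end{prop}

\begin{proof}
Let $g=g^i_{k,l}$ with $k\sim N$. By Lemma \ref{lem:kernel} and Cauchy--Schwarz,
\[
|e^{\pm it|\nabla|}g(x)|^2\lesssim\langle t/N\rangle^{-3}\|g\|_{L^1}\int\langle|t|-|x-y|\rangle^{-10}|g(y)|\,dy.
\]
We apply \eqref{eq:vflux} with $z'=(0,y)$ and then the $L^1$-version of \eqref{eq:gsum}. This gives
\[
\int\langle t/N\rangle^3\cS_N^2v^4\,dz\lesssim\cE\sum_i\sum_{k\sim N}\sum_l\|g^i_{k,l}\|_{L^1}^2\lesssim N^{-2s}\cE.
\]
By \eqref{eq:ven}, we also have $\int\langle t/N\rangle^{-3}|\partial v|^2\,dz\lesssim N\cE$. The claim follows from Cauchy--Schwarz.
\end{proof}

\begin{prop}[Energy increment for unit-scale randomizations]\label{prop:wiener}
For every unit-scale randomization, $\int\cS_N^*h\,dz\lesssim N^{\frac38-s}\cE^{\frac54}$.
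\end{prop}

\begin{proof}
\emph{Step 1: Sorting the cubes.} The four choices of $(i,\pm)$ are treated alike. We may therefore replace $\cS_N$ by $\cS=(\sum_{k\sim N,\,l}|e^{it|\nabla|}g_{k,l}|^2)^{1/2}$, where the $g_{k,l}$ satisfy \eqref{eq:gsum}. For $\eta\in2^\Z$, let $\cX=\{Q:\eta<h_Q\le2\eta\}$. By \eqref{eq:vint},
\begin{equation}\label{eq:count}
\#\cX\lesssim\cE^2\min(\eta^{-4/3},\eta^{-2}).
\end{equation}
By \eqref{eq:ven}, $\cX$ is empty unless $\eta\le2\cE$. In that case, the parameter
\[
\tau=\Big(\frac{4\cE^2}{N\eta^2}\Big)^{1/4}
\]
satisfies $N\tau\ge1$. We call $Q\in\cX$ heavy if $\int_Q|\partial v|^2>\tau^{-3/2}\cE$, and light otherwise. We will show that
\begin{equation}\label{eq:level}
\sum_{Q\in\cX}\int_Q\cS h\,dz\lesssim N^{-s}\big(N\tau\eta^2\,\#\cX\big)^{1/2}.
\end{equation}

\emph{Step 2: Heavy cubes.} Each $\cQ_j$ contains at most $4\tau^{3/2}$ heavy cubes. By H\"older's inequality and \eqref{eq:loccon}, their total contribution is at most a multiple of
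\[
\tau^{1/2}\sum_j\Big(\sum_{Q\in\cQ_j}\sup_Q\cS^6\Big)^{1/6}\Big(\sum_{Q\in\cX\cap\cQ_j}h_Q^2\Big)^{1/2}\lesssim\tau^{1/2}\|\cS_N^*\|_{L_t^2L_x^6}\,\eta\,(\#\cX)^{1/2}.
\]
By \eqref{eq:Sstrich}, this is bounded by the right-hand side of \eqref{eq:level}.

\emph{Step 3: Light cubes.} Let $\Lambda$ be the union of the light cubes and let $\tilde h=1_\Lambda h$. Put $b_{k,l}=\cS^{-1}e^{it|\nabla|}g_{k,l}$, with $b_{k,l}=0$ where $\cS=0$. In the Hilbert space $\ell^2_{k,l}L^2_x$, consider the vectors
\[
\Psi_j=\Big(\int_j^{j+1}e^{-it|\nabla|}\widetilde P_k\big(b_{k,l}\tilde h\big)(t)\,dt\Big)_{k,l}.
\]
Only finitely many are non-zero, and
\[
\int\cS\tilde h\,dz=\Big\langle(g_{k,l})_{k,l},\sum_j\Psi_j\Big\rangle\lesssim N^{-s}\Big\|\sum_j\Psi_j\Big\|.
\]
Since $\sum_{k,l}|b_{k,l}(z)||b_{k,l}(z')|\le1$, Lemma \ref{lem:kernel} implies
\[
|\langle\Psi_j,\Psi_{j'}\rangle|\lesssim\int_{j\le t<j+1}\int_{j'\le t'<j'+1}K_N(z-z')\,\tilde h(z)\tilde h(z')\,dz'\,dz.
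\]
For $j=j'$, the kernel is $O(\langle x-x'\rangle^{-5})$, so Schur's test gives $\|\Psi_j\|^2\lesssim\sum_{Q\in\cX\cap\cQ_j}h_Q^2$. Hence
\[
\sum_{|j-j'|\le2N\tau}|\langle\Psi_j,\Psi_{j'}\rangle|\lesssim N\tau\sum_j\|\Psi_j\|^2\lesssim N\tau\eta^2\,\#\cX.
\]
If $|j-j'|>2N\tau$, then $|t-t'|\ge N\tau$. We use
\[
2h(z)h(z')\le v^4(z)|\partial v(z')|^2+v^4(z')|\partial v(z)|^2,
\]
the flux estimate \eqref{eq:vflux}, and the definition of a light cube. They give
\[
\sum_{|j-j'|>2N\tau}|\langle\Psi_j,\Psi_{j'}\rangle|\lesssim\tau^{-3/2}\cE\int_\Lambda|\partial v|^2\,dz\le\tau^{-3}\cE^2\,\#\cX=\tfrac14N\tau\eta^2\,\#\cX.
\]
This proves \eqref{eq:level}.

\emph{Step 4: Summation.} By \eqref{eq:count} and the definition of $\tau$, the right-hand side of \eqref{eq:level} is at most a multiple of
\[
N^{\frac38-s}\cE^{\frac14}\eta^{\frac34}(\#\cX)^{\frac12}\lesssim N^{\frac38-s}\cE^{\frac54}\min\big(\eta^{\frac1{12}},\eta^{-\frac14}\big).
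\]
This is summable over $\eta\in2^\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\varepsilon>0$ with $s>\frac12+\varepsilon$ in case (a) and $s>\frac7{12}+\varepsilon$ in case (b). Fix $\omega$ such that $(f_0^\omega,f_1^\omega)\in H^s\times H^{s-1}$ and the conclusions of Lemmas \ref{lem:prob} and \ref{lem:dom} hold. For a large dyadic $N_0$, set
\[
F=\sum_{N\ge N_0}F_N\qquad\text{and}\qquad f_i^{\mathrm{lo}}=f_i^\omega-\sum_{N\ge N_0}f_{i,N}^\omega.
\]
Then $u=F+v$ has the required data and solves \eqref{eq:nlw} if and only if $v$ solves \eqref{eq:forced} with $v_i=u_i+f_i^{\mathrm{lo}}$.

By Lemma \ref{lem:prob}, the norms of $F$ in $L_t^3L_x^6$, $L^4_tL^4_x$, and $L_t^4L_x^6$ are at most one for large $N_0$. The part of the random data not covered by that lemma has compact Fourier support and does not depend on $N_0$. Thus $\|f_0^{\mathrm{lo}}\|_{L^4}$ is bounded uniformly in $N_0$, and
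\[
\cE(0)\le A:=C_\omega N_0^{2-2s+2\varepsilon},
\]
where $C_\omega\ge1$ is independent of $N_0$.

Suppose that $\cE(T)\le2A$. We have $|(v+F)^3-v^3|\lesssim|F|^3+|F|v^2$. By Lemma \ref{lem:dom}, H\"older's inequality, and \eqref{eq:vint},
\begin{align*}
\cE(T)-\cE(0)&\lesssim\|F\|_{L_t^3L_x^6}^3A^{1/2}+\sum_{N\ge N_0}\Big(N^{-2}\|h_Q\|_{\ell^{4/3}}+N^\varepsilon\int\cS_N^*h\,dz\Big)\\
&\lesssim A^{1/2}+N_0^{-2}A^{3/2}+\sum_{N\ge N_0}N^\varepsilon\int\cS_N^*h\,dz.
\end{align*}
The first two terms are $o(A)$ as $N_0\to\infty$. In case (a), Proposition \ref{prop:micro} bounds the last term by a multiple of $N_0^{\frac12-s+\varepsilon}A$. In case (b), Proposition \ref{prop:wiener} bounds it by a multiple of
\[
N_0^{\frac38-s+\varepsilon}A^{\frac54}=C_\omega^{1/4}N_0^{\frac32(\frac7{12}-s+\varepsilon)}A.
\]
Both expressions are $o(A)$, and no constant depends on $T$. For large $N_0$, the bound $\cE(T)\le2A$ therefore implies $\cE(T)\le\frac32A$. By continuity, $E[v]\le2A$ on the entire forward interval of existence. Since $\cS_N$ is even in $t$, the same argument applies to negative times.

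Proposition \ref{prop:reduction} now shows that $v$ is global, belongs to $L_t^3L_x^6(\R\times\R^4)$, and has scattering states $(v_0^\pm,v_1^\pm)$. As $(f_0^{\mathrm{lo}},f_1^{\mathrm{lo}})\in\dot H^1\times L^2$, the function $u=F+v$ satisfies (i)--(iii) with $u_i^\pm=v_i^\pm-f_i^{\mathrm{lo}}$.
\end{proof}

\end{document}
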